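\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=26mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\lk}{\operatorname{link}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\title[Foliations between the first two Lagrange values]{The restricted three-body problem between the first two Lagrange values, for every mass ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the planar circular restricted three-body problem has a $3-2-3$ finite energy foliation for every mass ratio and every energy between the first two Lagrange values. Its binding consists of a retrograde orbit around each primary and the Lyapunov orbit. This was known for sufficiently small mass ratios, and for energies sufficiently close to the first Lagrange value. The proof rests on two non-perturbative results. Exactly one orbit stays between the primaries for all time, and it is periodic and hyperbolic. Every periodic orbit outside the binding links with one of the retrograde orbits.
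\end{abstract}
\maketitle

\section{Introduction}

The planar circular restricted three-body problem has compact regularized energy components precisely below the second Lagrange value. Below the first Lagrange value their structure is now known, since Birkhoff's conjecture has been proved. This paper answers the question that remains:

\smallskip
\emph{Does the flow have one and the same global structure on the whole interval between the first two Lagrange values, whatever the masses?}
\smallskip

In rotating coordinates the Hamiltonian is
\[
H_\mu(p,q)=\tfrac12|p+iq|^2-\frac{\mu}{|q-1+\mu|}-\frac{1-\mu}{|q+\mu|}-\tfrac12|q|^2,\qquad 0<\mu\le\tfrac12 .
\]
The heavy primary is the Earth and the light one is the Moon. We write $l_i$ for the Lagrange points and $L_i$ for their values. For $L_1<E<L_2$ the two primaries lie in one bounded Hill region. The regularized component over it is $\M_E\cong\RP^3\#\RP^3$.

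Conley \cite{Con} showed that, for $E$ close to $L_1$, the only orbit staying near $l_1$ is a hyperbolic Lyapunov orbit. Moeckel \cite{Mo04,Mo05} used isolating blocks and variational methods to study the neck far from equilibrium. A block continues the invariant set in the neck, but does not show that this set remains a single orbit.

The global theory uses the finite energy foliations of Hofer, Wysocki and Zehnder \cite{HWZ98,HWZ03}, which became available here through \cite{AFKP}. Liu and Salom\~ao constructed $3-2-3$ foliations for $\mu$ near $\frac12$ and $E$ slightly above $L_1$ \cite{LS25}. In \cite{LS26a}, the starting point of the present paper, they covered all of $(L_1,L_2)$, and energies slightly above $L_2$, for sufficiently small $\mu$. Birkhoff's conjecture for all $\mu$ and $E<L_1$ was then proved with computer assistance in \cite{LS26b} and \cite{B26}. The paper \cite{LS26b} also gives a $3-2-3$ foliation for each $\mu$ and $E$ slightly above $L_1$. By \cite{S26}, all compact regular levels are of contact type and carry Birkhoff sections. In each of these constructions of a $3-2-3$ foliation, the Lyapunov orbit is small and lies in a normal form chart at $l_1$. Here it need not.

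\subsection{Main results}
A \emph{$3-2-3$ foliation} of $\M_E$ is the projection of a finite energy foliation with three binding orbits $R^e,\Gamma,R^m$. Two planes asymptotic to $\Gamma$ form with it a sphere that divides $\M_E$ into two chambers. The chamber containing $R\in\{R^e,R^m\}$ is filled by a one-parameter family of planes asymptotic to the double cover $R^2$ and by one cylinder from $R^2$ to $\Gamma$. All leaves are transverse to the flow.

\begin{thm}\label{main}
For every $0<\mu\le\frac12$ and every $L_1(\mu)<E<L_2(\mu)$, the flow on $\M_E$ admits a $3-2-3$ foliation. Its binding consists of retrograde orbits $R^e,R^m$ around the primaries and the Lyapunov orbit $\Gamma$. Each chamber contains an orbit homoclinic to $\Gamma$.
\end{thm}

Together with \cite{LS26b,B26}, this gives a transverse foliation of known shape on every compact regular energy component. We do not treat the noncompact levels above $L_2$.

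The \emph{outer rays} are the two closed half-lines that remain when the open segment between the primaries is removed from their axis. The next theorem defines $\Gamma$ on the whole interval.

\begin{thm}\label{neck}
For the same $\mu$ and $E$, exactly one orbit $\Gamma\subset\M_E$ avoids the outer rays. It is periodic and positive hyperbolic, has Conley--Zehnder index $2$, depends smoothly on $E$, and shrinks to $l_1$ as $E\downarrow L_1$.
\end{thm}

\begin{thm}\label{link}
For the same $\mu$ and $E$, there are symmetric retrograde orbits $R^e,R^m$ such that every periodic orbit geometrically distinct from $R^e,R^m,\Gamma$ has positive linking number with $R^e$ or with $R^m$.
\end{thm}

\subsection{Idea of the proof}
In elliptic coordinates, a corrected momentum is monotone between the neck and each outer ray. This adapts a monotone quantity of Birkhoff \cite{Bi}, and it confines the orbits of Theorem~\ref{neck} to the neck. There the oscillation across the axis serves as a clock. In the system reduced by this clock, the product of the variations of position and momentum increases strictly. Hence the invariant set is uniformly hyperbolic at every energy, so it cannot bifurcate.

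For Theorem~\ref{link} we make no global index estimate. We express the linking number through the winding around a primary and the number of retrograde pericenters. We then show that the pericenters outweigh every retrograde half-turn. Finally, we continue the two holomorphic planes at $\Gamma$ from $E$ near $L_1$. Theorem~\ref{link} prevents bubbling and verifies the foliation criterion of \cite{LS25}.

All decimal constants below are bounds for explicit elementary expressions. No orbit is integrated numerically.

\section{A criterion for finite energy foliations}

Write $\A$ for the action and $\rot$ for the transverse rotation number of a contractible periodic orbit. We use two results of Liu and Salom\~ao.

\begin{thm}[{\cite[Theorem 1.3, Corollary 1.4, Section 3.1]{LS25}}]\label{crit}
Let $\M$ be the standard tight $\RP^3$ with an open ball removed, with a contact form and an adapted almost complex structure $\mathbb J$. Assume that:
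\begin{enumerate}
\item $\partial\M$ consists of a hyperbolic orbit $\Gamma$ of index $2$ and the projections of two nicely embedded $\mathbb J$-holomorphic planes asymptotic to $\Gamma$ from opposite directions;
\item the interior contains a $2$-unknotted orbit $R$ with self-linking number $-\frac12$ and $\rot(R^2)>1$;
\item no contractible periodic orbit in $\M\setminus(\partial\M\cup R)$ has rotation number $1$ and linking number $0$ with $R$.
\end{enumerate}
After a small change of $\mathbb J$ away from $\partial\M$, there is a finite energy foliation whose interior leaves are a family of planes asymptotic to $R^2$ and a cylinder from $R^2$ to $\Gamma$. Moreover, $\Gamma$ has a homoclinic orbit in $\M$.
\end{thm}

\begin{thm}[{\cite[Section 1.3, Theorem 1.6]{LS25}}]\label{start}
For each $\mu$ and all $E>L_1$ close to $L_1$, the flow on $\M_E$ is a reparametrized Reeb flow, and some adapted $\mathbb J$ has two planes as in \textup{(1)} at the Lyapunov orbit. They divide $\M_E$ into two copies of the standard tight $\RP^3$ with a ball removed.
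\end{thm}

\section{The planar circular restricted three-body problem}

Place one primary, of mass $m$, at $0$ and the other, of mass $\bar m=1-m$, at $1$. Put $q=x+iy$, $r=|q|$, $\rho=|q-1|$ and $f(r)=r^2+2/r-3$. After a reflection, the motion satisfies
\begin{equation}\label{eom}
\ddot q+2i\dot q=\nabla\Omega,\qquad |\dot q|^2=v^2:=2\Omega=mf(r)+\bar mf(\rho)-c,
\end{equation}
where $c=m\bar m-3-2E$. Our range is $c_2<c<c_1$, with $c_i$ corresponding to $L_i$. The equations are reversible under $q(t)\mapsto\bar q(-t)$. With $\sigma_1=m(r^{-3}-1)$, $\sigma_2=\bar m(\rho^{-3}-1)$ and $\sigma=\sigma_1+\sigma_2$, we have
\begin{equation}\label{wdot}
\nabla\Omega=-\sigma q+\sigma_2,\qquad \tfrac{d}{dt}(\dot y+2x)=-\sigma y .
\end{equation}

\subsection{Elliptic coordinates}
Until the end of Section~\ref{secneck}, take $m=\mu$. Set $q=\sin^2\frac{\xi+i\eta}2$ and
\[
s=\sin^2\tfrac\xi2,\quad h=\sinh^2\tfrac\eta2,\quad P=s(1-s),\quad Q=h(1+h),\quad d=1-2s,\quad\delta=\bar m-m .
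\]
Then $r=s+h$, $\rho=1-s+h$ and $D:=r\rho=P+Q$. A prime denotes $D\,d/dt$. With $\varphi=2U=Dv^2$, the regularized equations are
\[
\xi''=U_\xi+2D\eta',\qquad\eta''=U_\eta-2D\xi',\qquad \xi'^2+\eta'^2=\varphi .
\]
Expanding gives $\varphi=\varphi_0(s)-\Psi(s,h)$, where
\begin{equation}\label{poly}
\begin{gathered}
\Psi=Jh+Ih^2-(2+\delta d)h^3-h^4,\qquad \Psi_s=6\delta\textstyle\int_0^hD\,dh,\\
J=c+m+\delta s^2(3-2s),\qquad I=c+3s+3md,\\
U_{ss}=9P+Z+3(s-m)^2-3\delta dh,\qquad Z=c+3m\bar m .
\end{gathered}
\end{equation}

The inequality $\sigma>0$ in the next lemma underlies the syzygy theorem of \cite{Ni}. The contact property, and its proof by averaging, are due to \cite[Section 5]{S26}.

\begin{lem}\label{hill}
The bounded Hill region has the form $0\le h\le h_1(s)$. On it $\Psi_h>0$ and $\sigma>0$. The symplectic form has a primitive on $\M_E$ that is positive on the flow.
\end{lem}

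\begin{proof}
The cubic $\Psi_h$ has exactly one positive root, so $\varphi(s,\cdot)$ first decreases and then increases. Since $\varphi_0>0$ and the region is bounded, it has the stated form and $\Psi_h>0$ on it. The identity $\Psi_h=2D(\sigma_1r+\sigma_2\rho)-(r+\rho)v^2$ gives $\sigma_1r+\sigma_2\rho>0$. If one $\sigma_i$ is negative, it belongs to the larger distance. Hence $\sigma>0$.

Along orbits, $p\cdot\dot q=\dot x^2+\sigma y^2+\frac d{dt}(y\dot y+xy)$ with $p=\dot q+iq$. The function $y\dot y$ is continuous at collisions. So every invariant probability measure has positive action, and McDuff's criterion \cite{Mc} gives the primitive.
\end{proof}

\section{Uniform hyperbolicity in the neck}\label{secneck}

Let $\Lambda_E$ be the compact set of states whose whole orbit stays in $0\le\xi\le\pi$.

By \eqref{poly}, $\varphi_0$ is strictly convex. Let $\varphi_*=\varphi_0(s_*)>0$ be its minimum, and put
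\[
g=\sgn(s-s_*)\sqrt{\varphi_0-\varphi_*},\qquad \lambda=g_\xi/P,\qquad Y=\eta'^2+\Psi=\varphi_*+g^2-\xi'^2 .
\]
We call $s\le s_*$ the light side and $s\ge s_*$ the heavy side. Appendix~\ref{app} assigns to each side constants $\kappa\in(1,2]$, $\varepsilon,e_0,K,\Lambda,\Delta,T_0$ and an interval $\mathcal K$. Put $\varrho^2=1-1/\kappa$. Define the \emph{edges} $s_-<s_*<s_+$ by $\varphi_0=\kappa\varphi_*$, and call $[s_-,s_+]$ the \emph{box}. The appendix shows that, on each side of the box and for $Q\le\kappa\varphi_*/J$,
\begin{equation}\label{N0}
\begin{gathered}
\kappa\varphi_*\le\varepsilon JP,\qquad 3\delta\sqrt{\kappa\varphi_*P}\le e_0J,\qquad U_{ss}(s,0)\ge KP,\\
\Lambda\le\lambda^2\le\min\{22,\ U_{ss}(s,0)/P+\Delta\},\qquad |\tanh\eta|\le T_0,\\
h\le0.16,\quad \delta d\ge-0.06,\quad 4Q\le J,\quad(4.2+2\delta d)Q\le I-J\le\sqrt{1.25J}.
\end{gathered}
\end{equation}
With $\ell=2+\delta d$, formula \eqref{poly} gives
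\begin{align*}
\Psi-JQ&=h^2(I-J-\ell h-h^2),\\
(1+2h)(Q\Psi_Q-\Psi)&=h^2\big(I-J-2\ell h-(3+\ell)h^2-2h^3\big),\\
(1+2h)^3\Psi_{QQ}&=2(I-J)-6\ell Q-12h^2-16h^3 .
\end{align*}
The last line of \eqref{N0} therefore yields
\begin{equation}\label{psi}
JQ\le\Psi\le Q\Psi_Q\le1.1\Psi,\qquad -0.48\le\theta:=2Q\Psi_{QQ}/\Psi_Q\le\tfrac14 .
\end{equation}
In particular, the Hill region over the box lies in $Q\le\kappa\varphi_*/J$, where these bounds apply.

At an edge, let $P_e$ be the value of $P$, and let $\eta_e,h_e,Q_e$ be the largest values in the Hill region. Put $\chi=\frac{16}9(Q_e/P_e)^3\varsigma^2$, where $\varsigma=1-s_-$ on the light side and $\varsigma=s_+$ on the heavy side. Let $e_+=0$ on the light side and $e_+=e_0$ on the heavy side. Let $\gamma$ be the distance from the Moon to $l_1$. The appendix also verifies $s_+>\gamma$, $mf(\gamma)\le c$, and
\begin{gather}
2+\frac{(2\varepsilon+e_+-1)_+^2}{1+4\varepsilon-2\varepsilon e_+}+\frac\chi4<\varrho\sqrt\Lambda\qquad\text{(both sides)},\label{N1}\\
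9P+Z-3\delta Q_e>4(1+\varepsilon)^2P+\chi P_e\qquad\text{(light side, }0\le P\le P_e),\label{N2}\\
6+2c(1+d)>2(1+d)(1+\varepsilon)^2+(3.47\varepsilon+0.47)d+\chi\quad\text{(heavy side, }0\le d\le1-2\gamma).\label{N3}
\end{gather}

For a state over the box put $u=JQ/Y\in[0,1]$. Then $Q\le\varepsilon uP$, $\eta'^2\le(1-u)Y$ and $\frac12\sqrt P\,\Psi_s\le e_0u(1+\frac12\varepsilon u)P\sqrt Y$. Use $\sqrt{1-u}\le1-\frac u2-\frac{u^2}8$ and maximize the resulting quadratic in $u$. By \eqref{N1}, whenever $Y>0$,
\begin{equation}\label{force}
\sqrt{4D^2+\chi P^2}\,|\eta'|+\tfrac12\sqrt P\,\Psi_s\,\mathbf 1_{g>0}<\varrho\,g_\xi\sqrt Y .
\end{equation}

\subsection{Confinement}

\begin{lem}\label{box}
The set $\Lambda_E$ lies over the box.
\end{lem}

\begin{proof}
Let $F_2(\eta)=\int_0^\eta2Q\,d\eta$. On either side, let $\bar F$ be $F_2$ truncated at $\pm F_2(\eta_e)$, so that $|\bar F|\le\frac43Q_e^{3/2}$. Let $\psi=s/s_-$ for $s\le s_-$ and $\psi=(1-s)/(1-s_+)$ for $s\ge s_+$. The Lipschitz function
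\[
G=\xi'-F_2+\psi\bar F
\]
equals $\xi'$ on the edge. Put $\bar Q=Q$ for $h\le h_e$ and $\bar Q=0$ otherwise. The Cauchy--Schwarz inequality gives
\[
|G'-\sqrt P\,U_s|\le\sqrt{PB\varphi},\qquad B=4P(1+\bar Q/P_e)^2+\chi P_e .
\]
We claim that, beyond the edges,
\begin{equation}\label{outer}
\sgn(g)\,U_s>\sqrt{B\varphi}.
\end{equation}
On an edge this is \eqref{force} for $\xi'=0$, because there $|g|=\varrho\sqrt{\varphi_0}$ and $U_\xi=gg_\xi-\frac12\sqrt P\,\Psi_s$. Now move outward with $h$ fixed. At a first point of equality, the outward derivative of the difference of the two sides is
\begin{equation}\label{der}
U_{ss}-B-\tfrac12\sgn(g)B_s\sqrt{\varphi/B}.
\end{equation}
It suffices to show that this is positive.

On the light side $B_s\ge0$, and for $h\le h_e$ positivity follows from \eqref{N2}. For $h>h_e$, compare with $h=h_e$: the quantity $-U_s$ is at least as large, while $B$ and $\varphi$ are smaller.

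On the heavy side, a segment $h=\text{const}$ of the Hill region begins on the edge or at a point where $\varphi=0$. In the second case $U_s>0$ there, since $U_{ss}>0$ by the bounds that follow. For $s\ge\frac12$ we have $B_s\le0$ and $U_{ss}\ge c+\frac32+6P>B$, by \eqref{N3} with $d=0$. For $s\le\frac12$, the inequality $mf(\gamma)\le c$ shows that $\varphi(s,s)<0$, so $h<s$. It also gives $v^2\le f(\rho)$, so $\varphi\le12P(s-h)^2$. Since $U_{ss}\ge c+6s+3d(s-h)$, expression \eqref{der} is at least
\[
c+6s-4(1+\varepsilon)^2P-\chi s-(3.47\varepsilon+0.47)\,sd .
\]
This is positive by \eqref{N3} and $1/s\ge2(1+d)$. Thus \eqref{outer} holds.

So $G$ is strictly decreasing in $s\le s_-$ and strictly increasing in $s\ge s_+$; its derivative can vanish only on the outer rays, which contain no orbit arc. An excursion into $s<s_-$ would begin with $G\le0$ and end with $G\ge0$, which is impossible. A half-orbit cannot stay there either, since $G$ would be constant on its limit set. The heavy side is the same.
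\end{proof}

\begin{lem}\label{diamond}
On $\Lambda_E$ we have $Y>0$ and $|g|+\sqrt{1-\varrho^2}\,|\xi'|\le\varrho\sqrt Y$.
\end{lem}

\begin{proof}
Follow the orbit in the time direction in which $|g|$ increases, until $\xi'=0$, possibly in the limit. Let $g_1$ be the final value of $g$. We have $dY/d\xi=-4D\eta'+\sqrt P\,\Psi_s$, so \eqref{force} gives $d\sqrt Y/d|g|\le\varrho$. With $\bar\varrho=\sqrt{1-\varrho^2}$,
\[
\sqrt Y\ge\sqrt{\varphi_*+g_1^2}-\varrho(|g_1|-|g|)\ge\bar\varrho\sqrt{\varphi_*}+\varrho|g| .
\]
Hence $\xi'^2=\varphi_*+g^2-Y\le(\varrho\sqrt{\varphi_*}-\bar\varrho|g|)^2$. The term in parentheses is nonnegative in the box. Combining the two inequalities proves the lemma.
\end{proof}

\subsection{The cone field}

\begin{prop}\label{hyp}
The set $\Lambda_E$ is uniformly hyperbolic.
\end{prop}

\begin{proof}
\emph{Reduction.} Let $F=\int2P\,d\xi$, normalized to vanish at $s_*$. In the momenta $p=\xi'-F_2$ and $\pi=\eta'+F$, the Hamiltonian is $\mathcal H=\frac12(p+F_2)^2+\frac12(\pi-F)^2-U$. Put $T=\tanh\eta$ and $A=1+T^2$. The field
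\[
\mathcal R=T\partial_\eta+A\pi\partial_\pi
\]
is the radial field of the canonical pair $(\sinh\eta,\pi/\cosh\eta)$, and $\mathcal RQ=2Q$. We compute
\begin{align*}
\mathcal N&:=\mathcal{RH}=2QT\xi'+A\eta'\pi+Q\Psi_Q,\\
\mathcal V&:=\mathcal R^2\mathcal H-2\mathcal N=4Q^2T^2+2QT(1-T^2)\xi'+A^2\pi F+4T^2\eta'\pi+2Q^2\Psi_{QQ}.
\end{align*}
Let $(\mathcal I,\phi)$ be symplectic polar coordinates for this pair, so that $\mathcal R=2\mathcal I\partial_{\mathcal I}$. Where $\mathcal N>0$, solve $\mathcal H=0$ for $\mathcal I(\xi,p,\phi)$ and use $\phi$ as time. A solution $(\delta\xi,\delta p)$ of the reduced linearized equation satisfies
\[
\tfrac d{d\phi}(\delta\xi\,\delta p)=-\mathcal I_{pp}\,\delta p^2+\mathcal I_{\xi\xi}\,\delta\xi^2 .
\]
By implicit differentiation, the two coefficients are positive multiples of
\[
\mathcal P=1-\frac{4QT\xi'}{\mathcal N}+\frac{\xi'^2\mathcal V}{\mathcal N^2},\qquad
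\mathcal X=-\mathcal H_{\xi\xi}+\frac{2\mathcal H_\xi\,\mathcal{RH}_\xi}{\mathcal N}-\frac{\mathcal H_\xi^2\,\mathcal V}{\mathcal N^2}.
\]
We show that $\mathcal N,\mathcal P,\mathcal X>0$ on $\Lambda_E$. A nondegenerate quadratic form with positive definite derivative on a compact invariant set implies uniform hyperbolicity \cite{Le,Wo}.

\emph{Normalization.} Put $Y_1=\eta'^2+Q\Psi_Q\in[Y,1.1Y]$. For the rest of this proof write
\[
(x,y,\zeta,a,\hat g)=Y_1^{-1/2}(F,\eta',\xi',2QT,g),\qquad z^2=1-y^2,\qquad \beta=a\zeta,\qquad\alpha=|\hat g|/\varrho .
\]
Since $dF=2\,dg/\lambda$, Lemma~\ref{diamond} and \eqref{N0} give $\alpha\le1$ and
\[
|x|\le\alpha x_0,\qquad |\zeta|\le(1-\alpha)\sqrt{\kappa-1},\qquad a^2\le T^2z^2,\qquad\text{where }x_0=2\varrho/\sqrt\Lambda .
\]
The tables give $T_0^2\le0.42$, $(1+T_0^2)x_0\le0.6$ and $T_0\sqrt{\kappa-1}\le\frac12$. Therefore
\[
n:=\mathcal N/Y_1=1+T^2y^2+Axy+\beta\ge0.4 .
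\]

\emph{Positivity of $\mathcal P$.} We have $(x+y)(A^2x+4T^2y)\ge-A^2|xy|$ and $(1-T^2)|T|\le0.385$. Hence
\begin{align*}
n^2\mathcal P&=(n-\beta)^2+\zeta^2\big[(1-T^2)\beta+(x+y)(A^2x+4T^2y)+\theta z^2\big]\\
&\ge(1-0.6\alpha)^2-(1-\alpha)^2(0.865+0.86\alpha)>0 .
\end{align*}

\emph{Positivity of $\mathcal X$.} Put $o=-\mathcal H_\xi/\mathcal N$. Use $-\mathcal H_\xi=U_\xi+2P\eta'$ and $U_{\xi\xi}=PU_{ss}+U_\xi\cot\xi$ to get
\[
\mathcal X=PU_{ss}-4P^2-U_\xi\cot\xi+o^2(2A\mathcal N-\mathcal V)-2o\big[A(U_\xi-2PF)-\mathcal RU_\xi-\mathcal N\cot\xi\big].
\]
The coefficient $M=(2A\mathcal N-\mathcal V)/Y_1$ satisfies
\begin{align*}
M&=(2+2T^4)y^2+(2A-\theta)z^2-a^2+(1-T^2)^2xy-A^2x^2+(1+3T^2)\beta\\
&\ge M_0:=\tfrac74+T^2+(1-T^2)^2xy-A^2x^2-(1+3T^2)|\beta| .
\end{align*}
By \eqref{poly}, $AU_\xi-\mathcal RU_\xi=Agg_\xi+eP\sqrt{Y_1}$, where
\[
0\le e=\frac{3\delta}{\sqrt{PY_1}}\Big(\frac{2QD}{1+2h}-A\int_0^hD\,dh\Big)\le e_0(1+\tfrac32\varepsilon).
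\]
Let $k=\sgn(g)\cot\xi\,\sqrt{Y_1}/P$. The appendix shows that $k\in\mathcal K$. Completing the square in $o$ gives
\begin{equation}\label{X}
\frac{\mathcal X}{P^2}\ge\frac{U_{ss}(s,0)}P-4-\tfrac32\delta d_+\varepsilon-k\lambda\varrho\alpha-\frac{(A\omega\alpha+e\sgn g-kn)^2}{M_0},
\end{equation}
where $\omega=(\lambda-2F/g)\varrho$ lies between $(\sqrt\Lambda-4/\sqrt\Lambda)\varrho$ and $(\lambda-0.85)\varrho$.

Write $x=\alpha x_1$ and $\beta=(1-\alpha)\beta_1$, and freeze all quantities except $\alpha$. Then $n$ is affine and $M_0$ is concave in $\alpha$. So the right side of \eqref{X} is concave, and we need only check $\alpha=0$ and $\alpha=1$.

At $\alpha=0$ we have $M_0\ge1.04$, $n\le1.57$ and $|e\sgn g-kn|\le2.22$. The first three terms of \eqref{X} exceed $4.9$, and $4.9>2.22^2/1.04$.

At $\alpha=1$, divide the numerator and the denominator by $A^2$, and put $j=xy\in[-x_0,x_0]$. Differentiating shows that the least favourable values are $|T|=T_0$, $U_{ss}(s,0)=KP$ and $\lambda=\lambda_0:=\sqrt{K+\Delta}$. With $A_0=1+T_0^2$, it remains to check that
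\begin{equation}\label{N4}
K-4-\tfrac32\delta d_+\varepsilon-k\lambda_0\varrho-
\frac{\big((\lambda_0-0.85)\varrho+e_+(1+\frac32\varepsilon)-k(j+j')\big)^2}{A_0^{-2}\big(\frac74+T_0^2+(1-T_0^2)^2j\big)-x_0^2}>0
\end{equation}
for $k\in\mathcal K$, $|j|\le x_0$ and $A_0^{-1}\le j'\le1$. The left side is concave in each of $k,j,j'$, so only the endpoints matter. At these endpoints it exceeds $\frac12$ in every row of the tables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neck}]
By Lemma~\ref{box}, $\Lambda_E$ is locally maximal, and it is upper semicontinuous in $E$. By Proposition~\ref{hyp} and structural stability \cite[Chapter 18]{KH}, the flows on $\Lambda_E$ are orbit equivalent for nearby $E$. They are therefore orbit equivalent for all $E\in(L_1,L_2)$. As $E\downarrow L_1$, the states over the box converge to $l_1$. So for $E$ near $L_1$ the set $\Lambda_E$ is the Lyapunov orbit \cite{Con}. Hence $\Lambda_E$ is always one hyperbolic periodic orbit $\Gamma$. Its index and the sign of its multipliers are constant in $E$.
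\end{proof}

\section{Retrograde orbits and linking numbers}

In this section either primary is at the origin, so $0<m<1$. We write $q=re^{i\theta}$. The auxiliary letters of Section~\ref{secneck} receive new meanings.

\subsection{Rescaling}
Let $-d\in(-1,0)$ be the collinear equilibrium behind the primary, and let $c_d<c$ be its value. Put $k=(2+d)/(1+d)^2$ and $\Pi=1+\bar mk$. The equilibrium equation gives
\[
m=\Pi d^3,\qquad \frac{\bar m}\Pi=\frac{1-d^3}{1+k},\qquad \frac{c_d+3m}{\Pi d^2}=3+\frac{d(1-d^3)}{3+3d+d^2}\in[3,3.1].
\]
Set $C=c+3m$. Take $a=m/C$ as the unit of length and $\nu=mC^{-3/2}$ as the unit of time. Then $\ddot q+2i\nu\dot q=\nabla\Omega=-\sigma q+\sigma_2/a$, where $\sigma$ and $\sigma_2$ have been multiplied by $\nu^2$, and
\[
v^2=\frac2r-1+\nu^2r^2+\tau,\qquad\tau=2\sum_{n\ge2}\epsilon_nr^nP_n(\cos\theta),\qquad\epsilon_n=\bar m\nu^2a^{n-2}.
\]
Here $P_n$ is the Legendre polynomial. From $C>3\Pi d^2$ we get
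\begin{equation}\label{par}
a\le\frac d3,\qquad\nu^2+\tfrac34\epsilon_2\le\frac1{27},\qquad\epsilon_2\le\frac{1-d^3}{27(1+k)}\le0.016,\qquad\epsilon_3\le0.003 .
\end{equation}
The unscaled point $q=0.6\,m^{1/3}$ lies in the Hill region. This gives $C\le4.61\,m^{2/3}$, so $\nu\ge0.1$.

To bound the series, use $|P_n|\le1$, $|\partial_\theta P_2|\le\frac32$ and $|\partial_\theta P_n|\le n$. Sum the resulting geometric series, insert \eqref{par}, and maximize over $d$. For $r\le\frac32$ this gives $|\tau|\le\min(3\nu^2,4\epsilon_2)r^2$ and $|\tau_r|\le6\nu^2r$. It also gives the following bounds on absolute values. Slopes are difference quotients in $r$ at fixed $\theta$, with one radius at most $0.933$.
\begin{equation}\label{tidal}
\begin{array}{c|ccc}
&\text{value, }r\le0.933&\text{slope, }r\le0.933&\text{slope, }r\le1.465\\\hline
(r\tau)_r&0.11&0.27&0.4\\
\Omega_\theta&0.03&0.08&0.125
\end{array}
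\end{equation}

Let $s=\dot r$, let $t=-r\dot\theta$ be the retrograde tangential speed, and put $b=t-2\nu r$. The energy relation becomes
\begin{equation}\label{energy}
2/r=1+b^2+s^2+4\nu rb+(3\nu^2r^2-\tau).
\end{equation}
Its last term is nonnegative and nondecreasing for $r\le\frac32$. Where $t>0$, use $\vartheta=-\theta$ as time and denote its derivative by a prime. Then
\begin{equation}\label{sb}
s'=b-\Phi,\quad b'=-s-\Theta,\qquad \Phi=\frac{t^2+s^2+1-3\nu^2r^2-(r\tau)_r}{2t},\quad\Theta=\frac{\Omega_\theta}t .
\end{equation}

\subsection{Passages}
A \emph{passage} is an orbit arc between consecutive crossings of the axis $y=0$. It is \emph{direct}, \emph{retrograde} or \emph{returning} according as $\theta$ changes by $\pi$, $-\pi$ or $0$. Let $\Sigma$ be the part of the Hill region in
\[
\{\cos\theta\le\tfrac45,\ ar<d\}\cup\{r\le\tfrac32\}.
\]

\begin{lem}\label{weight}
On $\Sigma$ we have
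\begin{equation}\label{two}
\sigma r^2\ge0.88\,v,\qquad \sigma r+\sigma_2/a-v^2/(2r)-\tfrac43\nu v>0 .
\end{equation}
An orbit can leave $\Sigma$ only at a point where $\cos\theta\ge\frac45$ and $w:=\dot y+2\nu x\ge-0.42$.
\end{lem}

\begin{proof}
First let $\cos\theta\le\frac45$, and use unscaled variables. For $r\le1$ we have
\[
(1-1.6r+r^2)(1+1.8r+1.8r^2)^2\ge(1+r)^2,
\]
which implies $f(\rho)\le f(1+r)$. So at fixed $r$ the negative axis has the largest $v$ and the smallest $\sigma$ and $\sigma_2$. In particular the arc $r=d$ is forbidden, and it suffices to prove \eqref{two} on that axis.

Put $u=r/d$. Then $\sigma\ge\Pi(u^{-3}-1)$ and
\[
v^2+c-c_d=(d-r)^2\Big(\frac{2m}{rd^2}+1+\frac{2\bar m}{(1+r)(1+d)^2}\Big)\le\Pi d^2f(u).
\]
Thus $Cv^2/(\Pi d^2)^2$ is at most $3.1f(u)$ if $f(u)\le3.1$, and at most $\frac14(f(u)+3.1)^2$ otherwise. In the first case use $(1+u+u^2)^2\ge2.44\,u(2+u)$. In the second use $u\le0.34$. Both give $\sigma r^2\ge0.88\sqrt C\,v$, which is the first inequality.

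For $c=c_d$, the function $\phi=rv^2$ has a double zero at $r=d$ and satisfies $\phi_{rr}\ge6r$. Hence $-\phi_r\ge\sqrt{12}\,rv$. This persists for $c>c_d$, and it implies the second inequality.

Now let $\cos\theta\ge\frac45$ and $r\le\frac32$, in scaled variables. Here $\sigma_2\ge0$ and $\sigma\ge r^{-3}-\nu^2+\epsilon_2$. The first inequality follows from
\[
r^{-2}-2(\nu^2-\epsilon_2)r\ge0.88^2\big(2/r-1+(\nu^2+4\epsilon_2)r^2\big).
\]
This is linear in $(\nu^2,\epsilon_2)$ and holds at the vertices of \eqref{par}. The second follows from $2\sigma r^2-v^2\ge0.68$ and $\frac83\nu rv\le0.57$.

Finally, at an exit point we have $r\ge\frac32$, $\cos\theta\ge\frac45$ and $v^2\le\frac13+9\nu^2$. So $w\ge2.4\nu-v\ge-0.42$.
\end{proof}

In $\Sigma\cap\{y>0\}$, equations \eqref{wdot} and \eqref{two} give
\begin{equation}\label{dw}
-dw\ge0.88\sin\theta\,|d\theta| .
\end{equation}
A retrograde passage in $y>0$ starts with $w=b$ and ends with $w=-b$. Passages in $y<0$ reduce to these by reversibility. Hence \emph{every retrograde passage satisfies one of the following:}
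\begin{equation}\label{dich}
\begin{gathered}
\text{it stays in $\Sigma$, and the values of $b$ at its ends sum to at least $1.76$;}\\
\text{or } b\ge0.88\cdot1.8-0.42>1.16\text{ at its end on the negative axis.}
\end{gathered}
\end{equation}

\subsection{A nearly circular retrograde orbit}
The next construction is a quantitative form of Birkhoff's shooting from the two half-axes \cite{Bi}. Let
\[
\mathcal W=\{|s|\le0.12,\ 0.9\le b\le1.14\},\qquad q_n=\epsilon_nr^n/t,\qquad\nu_*=\min(\nu,0.15).
\]
We have $\epsilon_2\le\nu^2$ and $\epsilon_3=\bar m\,m^{1/3}\nu^{8/3}\le0.473\,\nu^{8/3}$. On $\mathcal W$, equations \eqref{par} and \eqref{energy} then give
\begin{equation}\label{win}
\begin{gathered}
r\le0.933,\quad t\ge1.08,\quad0.29\le4\nu r\le0.65,\quad rv\le1.045,\\
q_2\le0.0116,\quad q_3\le q_*:=0.0775\,\nu_*^2,\quad q_{n+1}\le0.28\,q_n .
\end{gathered}
\end{equation}
Moreover, $r^3/t$ varies on $\mathcal W$ by a factor less than $2.35$, and $r^4/t$ by a factor less than $3$.

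\begin{prop}\label{retro}
There is a symmetric periodic orbit $R$ in $\mathcal W$ that makes one retrograde turn and satisfies $b_R(0)+b_R(\pi)\le2.11$.
\end{prop}

\begin{proof}
For $0\le\vartheta\le\frac\pi2$ put $\mathsf U=2\nu y-\dot x$ and $\mathsf V=-w$. Then $b=\mathsf U\sin\vartheta+\mathsf V\cos\vartheta$ and $s=\mathsf V\sin\vartheta-\mathsf U\cos\vartheta$. The equations of motion are $\mathsf U'=M\cos\vartheta-\Upsilon$ and $\mathsf V'=-W\sin\vartheta$, where
\begin{gather*}
M=1+N-\tfrac32q_2(1+\cos^2\vartheta)-\sum_{n\ge3}q_nP_n,\qquad\Upsilon=\sum_{n\ge3}nq_nP_{n-1},\\
W=1+N+\tfrac32q_2\sin^2\vartheta+\sum_{n\ge3}q_n(\dot P_{n-1}-P_n),\qquad N=\frac{(t-1)^2+s^2-3\nu^2r^2}{2t}.
\end{gather*}
Here $\dot P_n$ is the derivative of the polynomial. We use one solution, labelled $+$, of this system. We use another, labelled $-$, of the mirrored system, in which $\epsilon_n$ is replaced by $(-1)^n\epsilon_n$. They form half of a symmetric periodic orbit if
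\[
\mathsf U_\pm(0)=0,\qquad\mathsf V_\pm(\tfrac\pi2)=\pm e\ \text{ for some }e,\qquad S:=\tfrac12(\mathsf U_+-\mathsf U_-)(\tfrac\pi2)=0 .
\]
Put $\mathsf u=\int_0^\vartheta((M-1)\cos-\Upsilon)$ and $\mathsf v=\int_\vartheta^{\pi/2}(W-1)\sin$. The first two conditions become the fixed point equations
\begin{equation}\label{fix}
b_\pm=1+(\mathsf v_\pm\pm e)\cos\vartheta+\mathsf u_\pm\sin\vartheta,\qquad s_\pm=(\mathsf v_\pm\pm e)\sin\vartheta-\mathsf u_\pm\cos\vartheta .
\end{equation}

\emph{Invariance.} On $\mathcal W$ we have $-0.012\le N\le0.046$. The series in $M$, $\Upsilon$ and $W$ are at most $0.003$, $0.0083$ and $0.01$ in absolute value. So for continuous functions with values in $\mathcal W$, the right sides of \eqref{fix} satisfy
\begin{equation}\label{apri}
\begin{gathered}
-0.022-0.036\sin^2\vartheta\le b_\pm-1\mp e\cos\vartheta\le0.068,\\
-0.085\sin\vartheta\cos\vartheta\le s_\pm\mp e\sin\vartheta\le0.131\sin\vartheta\cos\vartheta .
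\end{gathered}
\end{equation}
For $|e|\le0.07$ they take values in the interior of $\mathcal W$.

\emph{The sign of $S$.} Consider a fixed point with $e=0.07$, and write $[\,\cdot\,]$ for half the difference of the $+$ and $-$ values. Let $M^0,W^0$ be the functions of $(s^2,b,\vartheta)$ obtained by dropping all $\epsilon_n$ with $n\ge3$. They are the same for both systems. Differentiating them with the help of \eqref{energy} shows that their $s^2$-derivatives lie in $[0,\frac12]$ and their $b$-derivatives lie in $[0,0.35]$. Explicitly, with $\mathsf k=3\nu^2+3\epsilon_2(1+\cos^2\vartheta)$,
\[
2M^0_b=(1+2\nu r_b)\Big(1-\frac{1+s^2-\mathsf kr^2}{t^2}\Big)-\frac{2\mathsf krr_b}t,\qquad r_b=\frac{-t}{r^{-2}+2\nu b+(3\nu^2-2\epsilon_2P_2)r}.
\]
By \eqref{apri}, the midpoint of $b_+$ and $b_-$ is at least $0.94$. The formula then shows that the mean of $M^0_b$ between them is at least $\nu_*$. Also by \eqref{apri}, $[s^2]\ge-0.0121\cos\vartheta\sin^2\vartheta$.

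The dropped part of $\mathsf U'_\pm$ is $-\sum_{n\ge3}(\pm1)^nq_nF_n$, with $F_n=nP_{n-1}+P_n\cos\vartheta$. There is a further error of at most $0.14\,q_*\cos\vartheta$, caused by the change in $r$. On $[0,\frac\pi2]$ the positive and negative parts of $F_3$ have integrals $2.148\ldots$ and $0.675\ldots$. Also $\int|F_4|\le3.11$, and $\int|F_n|\le\frac34(n+1)$ for $n\ge5$. For even $n$, only the variation of $q_n$ contributes to the half difference. By \eqref{win}, the half difference of the dropped parts has integral at most $2.8\,q_*$ in absolute value over $[0,\frac\pi2]$, and at most $3.4\,q_*$ over any $[0,\vartheta]$.

Thus \eqref{fix} gives $[b]\ge\phi+\mathcal L[b]$, where
\[
\phi=(0.0684-0.0102\cos\vartheta)\cos\vartheta-0.0072\sin\vartheta .
\]
Here $\mathcal L$ is the integral operator built from the mean $b$-derivatives of $M^0$ and $W^0$. It has a nonnegative kernel and norm at most $0.35$. The function $\phi$ is negative only within $0.11$ of $\frac\pi2$, where the term $\sin\vartheta\int_0^\vartheta$ of $\mathcal L\phi$ dominates the other one. So $\mathcal L\phi\ge0$, and hence $[b]\ge\phi$. Integrating $[\mathsf U']$ gives
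\[
S\ge0.043\,\nu_*-0.0012-2.8\,q_*>0\qquad(0.1\le\nu_*\le0.15).
\]
Exchanging the labels gives $S<0$ for $e=-0.07$. So \eqref{fix} and $S=0$ have Leray--Schauder degree $1$, and there is a solution.

Finally, $b_R(0)+b_R(\pi)=\int_0^{\pi/2}(W_++W_-)\sin$. On $\mathcal W$ we have $N\le0.0285+0.24(b-1.068)_+$. By \eqref{apri}, the last term vanishes for one of the two solutions, and is at most $0.017\cos\vartheta$ for the other. The integral is therefore at most $2(1.0285+0.0116+0.01)+0.0085<2.11$.
\end{proof}

\subsection{Rotation around $R$}
Let $R$ be as in Proposition~\ref{retro}. For a state with $r\le\frac32$, let $\Delta$ denote its difference from $R$ at the same $\theta$. Put $X=(\Delta s,\Delta b)$ and
\[
\mathcal Z=\{r\le\tfrac32,\ \Delta b\ge-0.52\}.
\]
On $\mathcal Z$ we have $t>b\ge0.38$, and $r\le1.465$ by \eqref{energy}. Let $\kappa=0.7$ where $\Delta b\le0$ and $\kappa=1$ elsewhere. Define an angle $H$ modulo $4\pi$ by requiring that $(\Delta s,\kappa\Delta b)$ be a positive multiple of $-(\sin\frac H2,\cos\frac H2)$.

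\begin{lem}\label{twist}
On $\mathcal Z\setminus R$, the function $t(H'-1)$ is bounded below by a positive constant. Where $\Delta b\le0$, we have $|\Delta\Theta|\le0.26|X|$.
\end{lem}

\begin{proof}
From \eqref{sb} and $\Delta t=\Delta b+2\nu\Delta r$ we obtain $t(H'-1)=\kappa\mathcal Q/(\Delta s^2+\kappa^2\Delta b^2)$, where
\begin{align*}
\mathcal Q={}&\big(b_R+2\nu r-(\kappa^{-1}-1)t\big)\Delta s^2-2s_R\Delta s\Delta b+(1-\kappa)t\,\Delta b^2+\omega\,\Delta b\Delta t\\
&+\Delta b\big[(\nu^2(3r_R-r)-2\nu b)\Delta r+\Delta(r\tau)_r\big]+2\Delta s\,(\Delta\Omega_\theta-\Theta_R\Delta t).
\end{align*}
Here $\omega=2\Phi_R-t_R$. By \eqref{tidal} and \eqref{win}, $0.81\le t_R\omega\le1.13$ and $|\Theta_R|\le0.028$. Put $\mathsf s=t_R|\Delta s|$ and $\mathsf b=|\Delta b|$.

We first bound $\Delta r$. If $\Delta r\ge0$, then \eqref{energy} gives
\[
\big(2/(rr_R)+4\nu b\big)\Delta r\le-(b+b_R+4\nu r_R)\Delta b+0.24|\Delta s| .
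\]
For $0.29\le u\le0.65$ and $b\ge0.38$ we have $1.045(2b+0.52+u)\le1.25(1+b^2+2bu)$. Taking $u=4\nu r_R$ and using \eqref{energy} again, we get
\[
t_R\Delta r\le1.25(\Delta b)_-+0.18\,\mathsf s .
\]
If $\Delta r\le0$, then $0\le v-v_R\le(s\Delta s+t\Delta t)/v$. The formula for $v^2$ and \eqref{win} give
\[
t_R|\Delta r|\le1.2(v-v_R)\le1.2\big|(\Delta s,(\Delta b)_+)\big| .
\]

Next replace $\omega$ by $0.81/t_R$. This is an underestimate unless $\Delta b\Delta t<0$. In that event it changes $t_R\mathcal Q$ by at most $0.001\,\mathsf s^2$ if $\Delta b\le0$, and by at most $0.02|X|^2$ if $\Delta b\ge0$. Let $B$ be the resulting total coefficient of $\Delta b\Delta r$. Using \eqref{tidal}, and $t\le b_R+2\nu r$ when $\Delta b\le0$, we find:
\[
\begin{array}{cc|c|l}
\Delta b&\Delta r&\text{bound on }B&\text{lower bound for }t_R\mathcal Q\\\hline
\le0&\ge0&B\le0.58&0.52\,\mathsf s^2-0.70\,\mathsf{sb}+0.26\,\mathsf b^2\\
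\le0&\le0&B\ge-0.5&0.23\,\mathsf s^2-0.86\,\mathsf{sb}+0.93\,\mathsf b^2\\
\ge0&\ge0&B\ge-0.7&0.9\,\mathsf s^2-0.5\,\mathsf{sb}+0.8\,\mathsf b^2\\
\ge0&\le0&B\le0.37&0.73\,\mathsf s^2-0.24\,\mathsf{sb}+0.81\,\mathsf b^2-0.53(\mathsf s^2+\mathsf b^2)
\end{array}
\]
All four forms are positive definite. This proves the first claim.

For the second, note that $t\Delta\Theta=\Delta\Omega_\theta-\Theta_R\Delta t$. If $\Delta r=u|X|\ge0$, then $u\le1.18$, $t\ge0.56+0.104u$ and $t|\Delta\Theta|\le(0.125u+0.028)|X|$. If $\Delta r\le0$, then $t\ge0.9-\min(|X|,0.52)$ and $t|\Delta\Theta|\le\min(0.089|X|,0.03)+0.031|X|$. Both cases give the bound $0.26$.
\end{proof}

From now on take $H\in(-2\pi,2\pi)$ off the set $\mathcal C=\{\Delta s=0,\Delta b>0\}$ of retrograde pericenters. By Lemma~\ref{twist}, the flow is transverse to $\mathcal C$.

\begin{lem}\label{stay}
Consider orbits without collisions.
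\begin{enumerate}
\item[(i)] An orbit that starts with $\Delta b\ge-0.35$ and $H\ge0$ stays in $\mathcal Z$ until it crosses $\mathcal C$.
\item[(ii)] Suppose that a retrograde passage misses $\mathcal C$, and that its ends lie in $\mathcal Z$ and satisfy $-\pi<H_0\le0\le H_1<\pi$ and $\Delta b_0+\Delta b_1\ge-0.35$. Then $H_1-H_0>\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
While $|H|<\pi$, Lemma~\ref{twist} gives $H'>1$ and
\[
(\log|\Delta b|)'\le-0.7\tan\tfrac H2+0.26\sec\tfrac H2 .
\]
Integrating the positive part shows that $|\Delta b|$ grows by a factor at most $1.11$ while $0\le H<\pi$. Once $H>\pi$, we have $\Delta b>0$. This proves (i).

From $H=-2\phi$ to $H=0$ the growth factor is at most $g(\phi)=(1+\sin\phi)^{0.52}/\cos^2\phi$. By Jensen's inequality,
\[
1/g(\phi)+1/g(\tfrac\pi2-\phi)\ge(1+2^{-1/2})^{-0.52}>0.757 .
\]
Suppose that $H_1-H_0\le\pi$. Then one end has $|\Delta b_i|\,g(|H_i|/2)\le0.35/0.757$. By reversibility we may assume that it is the initial end. Since $1.11\cdot0.35/0.757<0.52$, the whole passage stays in $\mathcal Z$. But then $H$ increases by more than $\pi$, a contradiction.
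\end{proof}

\subsection{The linking number}
The closure of $\mathcal C$ is an annulus from $R$ to the circle of collision states. The states over the negative axis form a disk whose boundary covers this circle twice. Twice the annulus together with the disk therefore bounds $2R$. So a loop with winding number $\mathsf w$ around the primary and intersection number $j$ with $\mathcal C$ satisfies
\begin{equation}\label{lkf}
\lk(\,\cdot\,,R)=j+\tfrac12\mathsf w .
\end{equation}
The signs can be read off in the rotating Kepler problem. Let $z=z_1+iz_2=\sqrt q$ be the Levi-Civita coordinate.

\begin{prop}\label{one}
Let $P$ be a periodic orbit geometrically distinct from $R$. Then $\lk(P,R)\ge0$. If equality holds, then $z_1$ does not change sign along $P$.
\end{prop}

\begin{proof}
Consider an orbit with no collisions that crosses the axis transversally, and never with $H\in\pi\mathbb Z$. Such orbits are dense. Call a crossing \emph{strong} if $r\le\frac32$ and $\Delta b\ge-0.35$. Give it the weight $\mathsf h=\lfloor H/\pi\rfloor+\frac12\in\{\pm\frac12,\pm\frac32\}$. Give every other crossing the weight $0$. For a passage with end weights $\mathsf h_0,\mathsf h_1$ and $j$ crossings of $\mathcal C$, define the \emph{gain}
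\[
\mathcal G=(\theta_1-\theta_0)/\pi+4j+\mathsf h_1-\mathsf h_0\in\tfrac12\mathbb Z .
\]
We show that $\mathcal G\ge0$.

If $j\ge1$, then $\mathcal G\ge-1+4-3=0$. If $j=0$ and $\mathsf h_0>0$, then Lemma~\ref{stay}(i) keeps the passage in $\mathcal Z$. It is then retrograde, and $H$ increases by more than $\pi$. So $(\mathsf h_0,\mathsf h_1)=(\frac12,\frac32)$ and $\mathcal G=0$. The case $j=0$, $\mathsf h_1<0$ is the reverse of this one.

There remains the case $j=0$, $\mathsf h_0\le0\le\mathsf h_1$. Only a retrograde passage needs an argument. On the negative axis, $b\ge0.55$ implies $r\le\frac32$. So \eqref{dich} and Proposition~\ref{retro} leave two possibilities. Either one end is strong with $\Delta b>0$, and then $\mathcal G\ge\frac12$. Or both ends are strong and satisfy the hypotheses of Lemma~\ref{stay}(ii), and then $\mathcal G=0$.

The same discussion identifies the passages of zero gain. They are the returning passages with no strong end, and the retrograde passages in the cycle of weights
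\[
-\tfrac12\to\tfrac12\to\tfrac32\to-\tfrac32\to-\tfrac12 .
\]
The number of consecutive cycles is bounded. Indeed, let $\tilde H$ be $H$ plus $4\pi$ times the number of previous crossings of $\mathcal C$. While all gains vanish, $\theta+\tilde H$ stays bounded at the crossings of the axis. It increases over the first step of the cycle, by Lemma~\ref{stay}(ii). The other three steps lie in $\mathcal Z$, where it increases at a definite rate in Levi-Civita time, by Lemma~\ref{twist}. These steps turn $z$ through $\frac32\pi$, so their duration in that time is bounded below. Each cycle thus adds a definite amount.

Now approximate $P$ over $N$ periods by an orbit of the above kind. By \eqref{lkf}, its total gain is $4N\lk(P,R)+O(1)$. Hence $\lk(P,R)\ge0$. Suppose that equality holds. By \eqref{wdot}, $y$ changes sign in each period. So for large $N$ the approximating orbit contains several periods made only of returning passages with no strong end. These all return to the same half-axis. In the limit, $z_1$ does not change sign on $P$, unless that half-axis is the negative one.

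We exclude this last case. Such a passage in $y>0$ starts with $w=b\le1.14-0.35$. By \eqref{dw}, it has $w<-0.79$ from the moment it reaches $\cos\theta=\frac45$. By Lemma~\ref{weight} and reversibility, all these passages stay in $\Sigma$. So $P\subset\Sigma$, and we may assume that $z_2\ge0$ on $P$. Direct differentiation gives
\[
\frac d{dt}\operatorname{Im}\big[\bar z(\dot q+\tfrac43i\nu q)\big]=-z_2\Big(\sigma r+\frac{\sigma_2}a-\frac{v^2}{2r}-\tfrac43\nu r\dot\theta\Big).
\]
The differentiated function is continuous at collisions, and the last factor is positive by \eqref{two}. So $z_2\equiv0$, which is impossible.
\end{proof}

\section{Dividing spheres and the proofs of the main results}

\subsection{Proof of Theorem~\ref{link}}
Apply Propositions~\ref{retro} and~\ref{one} to both primaries. Suppose that a periodic orbit other than $R^e,R^m$ has positive linking number with neither. Then neither $\sin\frac\xi2$ nor $\cos\frac\xi2$ changes sign along it. So it lifts to the strip $0\le\xi\le\pi$ and lies in $\Lambda_E=\Gamma$. \qed

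\subsection{The retrograde orbits as binding orbits}
Replace $\tau$ by $u\tau$, with $0\le u\le1$. The proof of Proposition~\ref{retro} is uniform in $u$. The degree argument therefore gives a connected family of orbits in $\mathcal W$ from $u=0$ to $u=1$. We choose $R$ at the end of this family.

At $u=0$ the orbit is the circular retrograde orbit of the rotating Kepler problem, because all other orbits in $\mathcal W$ precess. The spanning chain used for \eqref{lkf} deforms with the family, and the vector field has no zeros on it. So $R$, like the circular orbit, has self-linking number $-\frac12$. For the same reason, the frame $(\Delta s,\Delta b)$ computes the rotation number of $R^2$. By Lemma~\ref{twist}, the angle $H/2$ of the linearized flow advances by more than $2\pi$ over two turns. Hence $\rot(R^2)>1$. Finally, $\mathcal C$ gives an isotopy from $R$ to the collision circle, so $R$ is $2$-unknotted.

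\subsection{Proof of Theorem~\ref{main}}
Fix $E_0>L_1$ as in Theorem~\ref{start}. Positive primitives form a convex set. By Lemma~\ref{hill}, the contact form at $E_0$ therefore extends to a smooth family of contact forms for $E\in[E_0,L_2)$ whose Reeb flows reparametrize the given flows. Extend $\mathbb J$ to a smooth adapted family as well. By Theorem~\ref{neck}, $\Gamma$ stays hyperbolic of index $2$.

The two planes at $E_0$ are embedded and have Fredholm index $1$. They are automatically regular \cite{HWZ99}, so each continues locally uniquely in $E$. Let $[E_0,E_1)\subset[E_0,L_2)$ be the maximal interval on which both continue. By homotopy invariance of the intersection numbers of \cite{Si}, their projections remain embedded, disjoint from each other and disjoint from $\Gamma$. They are transverse to the flow and have extremal asymptotic winding \cite{HWZ95}, so they keep opposite directions of approach. Thus they form a sphere $\mathcal S_E$ isotopic to $\mathcal S_{E_0}$.

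\emph{Step 1: the foliation exists for $E_0\le E<E_1$.} The orbit $\Gamma$ does not wind around either primary. It also misses both annuli $\mathcal C$. Indeed, these lie within unscaled distance $0.933\,a\le0.311\,m^{1/3}$ of their primaries, whereas $\mu\le7\gamma^3$, $s_-\ge0.64\gamma$ and $s_+\le0.65$ by the appendix. By \eqref{lkf}, $\Gamma$ is unlinked with $R^e$ and $R^m$. Since the planes are transverse to the flow, both retrograde orbits miss $\mathcal S_E$.

Their homology classes place them in different chambers. Cutting a $2$-disk along $\mathcal S_E$ shows that each is $2$-unknotted in its chamber. By Gray stability, Colin's theorem on isotopic spheres \cite{Co} and the uniqueness of the tight structure on $\RP^3$ \cite{Et}, each chamber is a standard tight $\RP^3$ with a ball removed.

A periodic orbit in one chamber is unlinked with the retrograde orbit of the other. So Theorem~\ref{link} implies hypothesis (3) of Theorem~\ref{crit}. That theorem gives a foliation and a homoclinic orbit in each chamber. The two almost complex structures agree near $\mathcal S_E$, so the foliations join to a $3-2-3$ foliation. Stokes' theorem on the two cylinders gives
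\begin{equation}\label{act}
\A(\Gamma)<2\A(R^e),\qquad\A(\Gamma)<2\A(R^m).
\end{equation}

\emph{Step 2: $E_1=L_2$.} Suppose not. Take planes $\tilde u_n$ from one of the two families, at energies $E_n\uparrow E_1$. After passing to a subsequence, the retrograde orbits converge to orbits $R^e,R^m$ as in Proposition~\ref{retro}.

Let $P$ be a periodic orbit at energy $E_1$ that is a limit of loops in the projected planes. We claim that $\A(P)\ge\A(\Gamma)$. The orbit $P$ is contractible. If it covers $R^e$ or $R^m$, it does so an even number of times, and the claim follows from \eqref{act}. Otherwise it is unlinked with both, because the approximating loops bound disks that miss the retrograde orbits. Then $P$ covers $\Gamma$, by Theorem~\ref{link}.

Now use the standard bubbling analysis \cite{HWZ98}. Normalize $\tilde u_n$ so that its $\R$-component has minimum $0$ at the origin, and so that the unit disk carries half of its area. A bubble would have area at most $\frac12\A(\Gamma)$ unless it formed on the unit circle. The claim excludes such a bubble. A bubble on the circle would create a negative puncture of the limit, which is impossible because the $\R$-components are bounded below. So a subsequence converges to a nonconstant finite energy plane.

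By the claim, this plane has area at least $\A(\Gamma)$, so no area is lost at infinity. Consequently all large circles are mapped by $\tilde u_n$, uniformly in $n$, close to periodic orbits. The orbit $\Gamma$ is isolated in the space of such loops. By connectedness, these circles are all mapped close to $\Gamma$. The limit is therefore a plane asymptotic to $\Gamma$ in the same relative homotopy class. It is embedded and regular as before, so the family continues past $E_1$. The same holds for the other family, which contradicts the choice of $E_1$.

Since $E_0$ can be taken arbitrarily close to $L_1$, the theorem follows. \qed

\appendix
\section{The constants in the neck}\label{app}

We return to the notation of Section~\ref{secneck}. Put $D_*=\gamma(1-\gamma)$ and $d_*=1-2\gamma$, and let $\sigma_*$ be the value of $\sigma$ at $l_1$. The equilibrium equation gives
\[
\sigma_*=\frac{3+D_*^2}{1-2D_*-D_*^2},\qquad\delta=\frac{d_*(1+D_*^2)}{1-2D_*-D_*^2},\qquad m=\frac{\gamma^2D_*\sigma_*}{1-\gamma^3}.
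\]
On $0<\gamma\le\frac12$, the quantities $D_*,\sigma_*,m,m/D_*^2,c_1$ increase, while $d_*$, $\delta$ and $j=2d_*+\delta$ decrease. Write $s=\gamma+D_*t$ and $w=(c_1-c)/D_*^2$. Then $s_*\le\gamma$, and the following identities are exact:
\begin{equation}\label{scaled}
\begin{gathered}
\hat P:=P/D_*=1+d_*t-D_*t^2,\qquad J/D_*^2=4\sigma_*-w+6\delta\textstyle\int_0^t\hat P\,dt,\\
\varphi_0/D_*^3=w\hat P+(3+2\sigma_*)t^2+jt^3-D_*t^4 .
\end{gathered}
\end{equation}
Moreover, $\lambda^2P$ is the mean of $U_{ss}(\cdot,0)$ between $s_*$ and $s$, with weight $|U_s|$. This weight increases towards $s$, and $U_{sss}(\cdot,0)=3(2d+\delta)$. Hence
\begin{equation}\label{lam}
|\lambda^2P-U_{ss}(s,0)|\le\tfrac32|s-s_*|\max|2d+\delta| .
\end{equation}
If $2d+\delta\ge0$ on the interval, the difference has the sign of $s_*-s$.

\subsection*{The energy range}
Let $u$ be the distance from the Moon to $l_2$, and put $r=3u/(3+2u)$. Since $c_1\le mf(r)+\bar mf(1-r)$, the equilibrium equation at $l_2$ gives
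\[
c_1-c_2\le m\big(\tfrac43+\tfrac4{27}u^2-\tfrac{16}{25}u^3\big)\le1.34\,m .
\]
Also, $c_2=\min_u(mf(u)+\bar mf(1+u))$ is concave in $m$. It exceeds $0.742$ at $m=0.32$ and at $m=0.44$, and it exceeds $0.706$ at $m=0.5$. These facts give the bound $w\le W$ and the lower bound for $c$ in Table~\ref{t1}.

\subsection*{The tables}
Each row covers an interval $[\gamma_1,\gamma_2]$, where $\gamma_1$ is the entry of the previous row, or $0$. In this paragraph, subscripts $1$ and $2$ denote the values of $\sigma_*,D_*,d_*,\delta,j$ at these endpoints. Let $Z_1$ be the lower bound for $c$ plus the value of $3m\bar m$ at $\gamma_1$. Every entry comes from \eqref{scaled} and \eqref{lam}, by giving each factor its least favourable value and rounding outward.

On the light side, put $p=1-d_1\tau-D_2\tau^2$. The listed $\tau$ satisfies
\[
(3+2\sigma_1)\tau^2-j_1\tau^3-D_2\tau^4\ge W(\kappa-p).
\]
So this side of the box lies in $-\tau\le t\le0$. There $p\le\hat P\le1$ and $J/D_*^2\ge\hat J:=4\sigma_1-W-6\delta_1\tau$. We may take
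\[
\varepsilon=\frac{\kappa W}{p\hat J},\quad K=\Lambda=9+\frac{Z_1}{D_2},\quad\Delta=\frac{3(j_1+4D_2\tau)\tau}{2p},\quad k_0=\frac{(d_1+2D_2\tau)\sqrt{1.1\kappa W}}{2p^{3/2}},
\]
with $\mathcal K=[-k_0,0]$ and $e_0=0.42$. On both sides $Q\le\kappa WD_2/\hat J$ and $\tanh^2\eta=4Q/(1+4Q)$, which gives $T_0$.

\begin{table}[ht]\small
\[
\begin{array}{c|cc|ccccccccc}
\gamma_2&W&c\ge&\kappa&\tau&p&\hat J&\varepsilon&K&\Delta&k_0&T_0^2\\\hline
.05&.235&0&1.82&.17&.828&10.74&.05&9&1.0&.47&.01\\
.1&.553&.0218&1.78&.255&.764&11.21&.12&9.2&1.5&.74&.04\\
.15&.983&.084&1.72&.32&.730&11.92&.20&9.7&1.9&.97&.07\\
.2&1.562&.181&1.66&.38&.710&12.76&.29&10.3&2.2&1.17&.12\\
.25&2.335&.305&1.6&.435&.703&13.70&.39&11.0&2.3&1.32&.17\\
.3&3.353&.443&1.55&.48&.711&14.69&.50&11.9&2.4&1.41&.23\\
.325&3.969&.575&1.5&.47&.763&16.55&.48&12.9&1.9&1.17&.25\\
.35&4.665&.632&1.5&.50&.768&16.95&.54&13.3&1.9&1.20&.28\\
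.375&5.444&.679&1.5&.52&.780&17.30&.61&13.7&1.8&1.19&.31\\
.4&6.312&.711&1.5&.55&.789&17.51&.69&14.1&1.7&1.19&.35\\
.425&7.27&.727&1.5&.57&.806&17.61&.77&14.4&1.6&1.15&.38\\
.45&7.81&.742&1.5&.57&.834&18.08&.78&14.6&1.3&1.03&.40\\
.475&8.13&.742&1.5&.57&.861&18.64&.76&14.8&1.1&.89&.40\\
.5&8.75&.706&1.5&.57&.890&18.73&.79&14.7&.8&.76&.42
\end{array}
\]
\caption{The light side.}\label{t1}
\end{table}

On the heavy side, put $p_+=1+d_2\tau-D_2\tau^2$. The listed $\tau$ satisfies
\[
(3+2\sigma_1)\tau^2+j_2\tau^3-D_2\tau^4\ge W(\kappa-p_+).
\]
Since $U_s(\gamma,0)=\frac12D_*^2d_*w$, this side lies in $-\tau_*\le t\le\tau$. Here $\tau_*=d_1W/(2(9p+K-9))$, with $p$ and $K$ from Table~\ref{t1}. On this interval
\begin{gather*}
\min(p_+,1-d_1\tau_*-D_2\tau_*^2)\le\hat P\le1+d_1\tau,\qquad P\le\tfrac14,\\
J/D_*^2\ge\hat J:=4\sigma_1-W-6\delta_1\tau_*,\qquad d_2-2D_2\tau\le d\le d_1+2D_2\tau_* .
\end{gather*}
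These bounds give $\varepsilon$, $e_0$, $K$ and $\mathcal K$ in Table~\ref{t2}. By \eqref{lam}, we may take $\Lambda=K-\frac32(j_1+4D_2\tau_*)(\tau+\tau_*)/p_+$. We may take $\Delta=0.6$ in the last three rows and $\Delta=0$ in the others.

\begin{table}[ht]\small
\[
\begin{array}{c|ccccccccc}
\gamma_2&\kappa&\tau&\hat J&\varepsilon&e_0&K&\Lambda&\mathcal K&T_0^2\\\hline
.05&2&.15&11.6&.05&.20&9&8.3&[0,.37]&.01\\
.1&2&.22&12.5&.10&.28&9.21&8.2&[0,.53]&.04\\
.15&1.92&.26&13.5&.15&.34&9.61&8.5&[0,.63]&.07\\
.2&1.84&.30&14.5&.21&.38&10.11&8.9&[0,.70]&.12\\
.25&1.75&.34&15.6&.28&.41&10.73&9.5&[0,.73]&.17\\
.3&1.66&.37&16.7&.35&.41&11.47&10.2&[0,.72]&.22\\
.325&1.55&.36&18.4&.35&.34&12.47&11.4&[0,.60]&.23\\
.35&1.55&.39&18.7&.40&.33&12.99&12.0&[0,.57]&.27\\
.375&1.55&.42&19.0&.46&.32&13.48&12.5&[0,.53]&.30\\
.4&1.55&.45&19.1&.53&.29&13.92&13.0&[-.03,.48]&.33\\
.425&1.55&.49&19.0&.61&.26&14.28&13.5&[-.17,.42]&.37\\
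.45&1.55&.52&19.1&.65&.21&14.59&13.9&[-.30,.33]&.39\\
.475&1.55&.54&19.4&.69&.14&14.79&14.3&[-.44,.23]&.40\\
.5&1.55&.58&19.1&.78&.08&14.78&14.5&[-.65,.13]&.42
\end{array}
\]
\caption{The heavy side.}\label{t2}
\end{table}

\subsection*{The inequalities}
The first two lines of \eqref{N0} hold by construction. For the third, use
\[
\frac{I-J}P=3+\frac{2\bar ms^2}{1-s}+\frac{2m(1-s)^2}s\ge3+4\sqrt{m\bar mP},\qquad0\le(I-J)_s\le3\delta .
\]
At $s=\gamma$ the ratio equals $3+4D_*^2(2-D_*)/(1-2D_*-D_*^2)$, which increases with $\gamma$. The inequality $4Q\le J$ follows from $4\kappa w\le\hat J^2D_*$; in the first row use $w\le5D_*$. The inequality $s_+>\gamma$ follows from $\varphi_*\ge(1-d_1\tau_*)\varphi_0(\gamma)$. The inequality $mf(\gamma)\le c$ is equivalent to $w\le\sigma_*(3-\gamma)/(3-3\gamma+\gamma^2)$.

Conditions \eqref{N1}, \eqref{N2}, \eqref{N3} and \eqref{N4} now follow by substituting the rows, with $\chi\le\frac{16}9\varepsilon^3\varsigma^2$. Conditions \eqref{N2} and \eqref{N3} are linear in $P$ and $d$ respectively, so only their endpoints need checking. There is one exception to direct substitution. For \eqref{N2} at $P=0$ in the first two rows, use $Q_e\le\gamma^2$ and $c\ge c_1-1.34m\ge7\gamma^2$.

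The closest case of \eqref{N1} is the row $\gamma_2=0.425$ of Table~\ref{t1}, where it reads $2.183<2.190$. The closest case of \eqref{N4} is the row $\gamma_2=0.3$ of Table~\ref{t1}, with $k=-1.41$, $j=x_0$ and $j'=1$. There its left side exceeds $7.43+3.17-10.03$.

\end{document}
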